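\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\U}{\mathbf U}
\newcommand{\Step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title[Poisson formulae for quasinormal modes]{Poisson formulae for quasinormal modes:\\ optimal tails on the line and\\ Kerr--de Sitter black holes}
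\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oltman and Pineau proved a Poisson formula for resonances of potentials on the line with analytic exponential tails, and applied it to each spherical harmonic on Schwarzschild--de Sitter spacetime. We replace analyticity of the tails by a much weaker growth condition, show that this condition is sharp, and show that the formula can fail for smooth tails.

We then prove a Poisson formula without separation of variables for analytic stationary spacetimes with a red shift. It applies to every subextremal Kerr--de Sitter black hole, where we also show that the number of quasinormal modes of modulus at most $R$ is comparable to $R^3$. On Schwarzschild--de Sitter spacetime it computes the unrenormalized flat trace of the static propagator.
\end{abstract}

\maketitle

\section{Introduction}

Waves outside a black hole ring down at complex frequencies called quasinormal modes, or resonances; see \cite[Chapter 5]{DZ}. A Poisson formula identifies the sum of $e^{-i\lambda t}$ over all resonances with a trace of the wave propagator. For compactly supported perturbations of Euclidean space such formulae go back to Lax--Phillips \cite{LP} and Melrose \cite{Me}. For manifolds that are exactly hyperbolic near infinity they are due to Guillop\'e--Zworski \cite{GZ} and Borthwick \cite{Bo}.

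Black hole metrics do not agree with an exact model near their horizons. Oltman and Pineau \cite{OP} nevertheless obtained a Poisson formula for Schwarzschild--de Sitter (SdS) spacetime. Their argument is one dimensional, so it treats one angular momentum at a time, and it requires analytic tails. We find the sharp substitute for the second restriction and remove the first.

\subsection{Trace formula on the line}
Let $P_V=-\p_x^2+V$ and $U_V(t)=\cos t\sqrt{P_V}$. In \cite{OP}, $V$ is smooth and equals $F_\pm(e^{\mp A_\pm x})$ for $\pm x\gg1$, where $A_\pm>0$, the $F_\pm$ are holomorphic near $0$, and $F_\pm(0)=0\neq F_\pm'(0)$. It is observed there that resonances are defined for smooth $F_\pm$, while a Poisson formula seems to need more.

We assume only that $V\in L^\infty(\R;\R)$ and that
\begin{equation}\label{hyp}
\Big|V(x)-\sum_{j=1}^{k-1}V_j^\pm e^{\mp jA_\pm x}\Big|\le M_k\,e^{\mp kA_\pm x},\qquad \pm x\ge0,\quad k\ge1,
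\end{equation}
for some real $V_j^\pm$ and some nondecreasing sequence $M_k\ge3$. This holds whenever the $F_\pm$ are smooth. One can take $M_k=C^k$ for analytic $F_\pm$, and $M_k=C^kk!^{s-1}$ for $F_\pm$ Gevrey of order $s$.

For $\Im\lambda>0$ let $f_\pm\sim e^{\pm i\lambda x}$, $x\to\pm\infty$, be the Jost solutions, and put $W(\lambda)=f_+'f_--f_+f_-'$. Lemma \ref{l:W} shows that
\[
d_V(\lambda):=\frac{W(\lambda)}{\Gamma(1-2i\lambda/A_+)\,\Gamma(1-2i\lambda/A_-)}
\]
is entire. We write $\Res_{A_+,A_-}(V)$ for its zeros. For the potentials of \cite{OP} these are the poles of the resolvent, together with the points $-ijA_\pm/2$ at which the \emph{resonant condition} $\mathcal{RC}^\pm_j$ holds \cite[\S1.3, Appendix B]{OP}. Put $\mathcal A_\pm(t)=-\frac12(e^{tA_\pm/2}-1)^{-1}$.

\begin{theorem}[Sharp formula on the line]\label{t:line}
{\rm(a)} If $V$ satisfies \eqref{hyp} with $\log\log M_k=o(k)$, then
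\begin{equation}\label{e:line}
\Tr(U_V(t)-U_0(t))=\tfrac12\sum_{\lambda\in\Res_{A_+,A_-}(V)}e^{-i\lambda t}+\mathcal A_+(t)+\mathcal A_-(t)-\tfrac12,\qquad t>0.
\end{equation}
The series converges absolutely on every test function.

{\rm(b)} For every $\beta>0$ there is a smooth $V$, with $C^\infty$ tails $F_\pm$, that satisfies \eqref{hyp} with $\log\log M_k\le\beta k+C$ and for which \eqref{e:line} is false. Its resolvent has no poles other than $0$.
\end{theorem}

Part (a) contains the main result of \cite{OP}, including the case of the resonant condition. In (b) the failure is not a matter of convergence, so no summation method can repair it. A similar contrast between smooth and ultradifferentiable systems was found by J\'ez\'equel \cite{J2} for Ruelle resonances.

\subsection{Trace formula for stationary spacetimes}
Let $X$ be a compact domain with smooth boundary in a real-analytic manifold of dimension $n$. Let $g$ be a real-analytic Lorentzian metric near $\R_t\times X$ for which $\p_t$ is a Killing field. Let $P$ be $\Box_g$ plus a first order operator with analytic, $t$-independent coefficients. We assume:
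\begin{itemize}
\item[(H1)] The slices $\{t\}\times X$ are spacelike. The boundary $\R\times\p X$ is spacelike, and future causal vectors point outward there.
\item[(H2)] Every null geodesic in $\R\times X$ orthogonal to $\p_t$ is past incomplete.
\end{itemize}
Condition (H2) expresses the red shift at horizons. Nothing is assumed about the other null geodesics, so trapping is allowed.

By (H1), the map $\U(t)\colon(u,\p_tu)|_{0}\mapsto(u,\p_tu)|_{t}$ for solutions of $Pu=0$ is a semigroup on $C^\infty(X;\C^2)$. Let $L$ be its generator. As in \cite{Va,Wa}, $\lambda$ is a \emph{resonance} if $\mathscr R_\lambda:=\bigcup_j\ker(L+i\lambda)^j\neq0$, and its multiplicity is $\dim\mathscr R_\lambda$. Let $\mathcal N(R)$ count the resonances with $|\lambda|\le R$.

If $K(t,x,y)$ is the kernel of $\U(t)$, its flat trace is
\[
\Tr^\flat\U(t):=\pi_*\iota^*\tr K,\qquad \iota(t,x)=(t,x,x),\quad\pi(t,x)=t.
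\]
We will see that this is a well-defined distribution on $(0,\infty)$.

\begin{theorem}[Poisson formula with a red shift]\label{t:main}
Under {\rm(H1)} and {\rm(H2)} we have $\mathcal N(R)=O(R^n)$ and
\begin{equation}\label{e:main}
\Tr^\flat\U(t)=\sum_{\lambda}e^{-i\lambda t},\qquad t>0.
\end{equation}
If an analytic circle action $\mathsf R_\vartheta$ on $X$ preserves $P$, then for each $\vartheta$
\begin{equation}\label{e:twist}
\Tr^\flat\big(\mathsf R_\vartheta^*\U(t)\big)=\sum_\lambda e^{-i\lambda t+ik_\lambda\vartheta},\qquad t>0,
\end{equation}
where the integers $k_\lambda$ are the weights of the action on $\mathscr R_\lambda$.
\end{theorem}

\subsection{Black holes}
For $m,\Lambda>0$ and $a\in\R$, the Kerr--de Sitter metric is
\begin{gather*}
g=\varrho^2\Big(\frac{dr^2}{\Delta_r}+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\Delta_\theta\sin^2\theta}{\Xi^2\varrho^2}\big(a\,dt-(r^2+a^2)d\phi\big)^2-\frac{\Delta_r}{\Xi^2\varrho^2}\big(dt-a\sin^2\theta\,d\phi\big)^2,\\
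\Delta_r=(r^2+a^2)\big(1-\tfrac{\Lambda r^2}3\big)-2mr,\qquad\Delta_\theta=1+\tfrac{\Lambda a^2}3\cos^2\theta,\\
\Xi=1+\tfrac{\Lambda a^2}3,\qquad\varrho^2=r^2+a^2\cos^2\theta.
\end{gather*}
It is \emph{subextremal} if $\Delta_r$ has four distinct real roots. The two largest, $r_-<r_+$, are the horizons. Following Petersen--Vasy \cite{PV1,PV2}, we fix any $r_0\in[r_-,r_+]$ and define time translation by
\[
T=\p_t+\omega_0\p_\phi,\qquad\omega_0=a/(r_0^2+a^2).
\]
We take $P=\Box_g$ and $X=[r_--\delta,r_++\delta]\times\mathbb S^2$, in the coordinates of \S\ref{s:check} that cross the future horizons.

\begin{theorem}[Kerr--de Sitter]\label{t:kds}
Formulae \eqref{e:main} and \eqref{e:twist} hold on every subextremal Kerr--de Sitter spacetime. Moreover, there is $C>0$ such that
\[
C^{-1}R^3\le\mathcal N(R)\le CR^3,\qquad R\ge C.
\]
\end{theorem}

For $a=0$ the upper bound is due to J\'ez\'equel \cite{J1}, who left the rotating case open. The lower bound for $a=0$ is due to Hitrik--Zworski \cite{HZ}; see Stucker \cite{St} for $\Lambda=0$. For small $a$, Dyatlov \cite{Dy} described the modes in strips. To our knowledge, neither a global bound nor a Poisson formula was known for any $a\ne0$.

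Now let $a=0$, $G=1-2m/r-\Lambda r^2/3$, and $\kappa_\pm=|G'(r_\pm)|/2$. Write the wave equation in the static region $(r_-,r_+)\times\mathbb S^2$ as $(\p_t^2+P_g)u=0$, and let $U_g(t)=\cos t\sqrt{P_g}$ on $L^2(G^{-1}r^2dr\,d\omega)$. The global formula of \cite{OP} uses a trace defined by subtracting $\mathcal A_++\mathcal A_--\frac12$ for each angular momentum. It turns out that the flat trace exists without any subtraction.

\begin{theorem}[Schwarzschild--de Sitter]\label{t:sds}
For $\varphi\in C_c^\infty((0,\infty))$, the kernel of $\int\varphi(t)U_g(t)\,dt$ is absolutely integrable over the diagonal. The resulting distribution is
\[
\Tr^\flat U_g(t)=\tfrac12\sum_\lambda e^{-i\lambda t}+\mathcal B_+(t)+\mathcal B_-(t),
\]
where the sum runs over the resonances of Theorem \ref{t:kds} and
\[
\mathcal B_\pm(t)=-\frac18\Big(1-\frac{6m}{r_\pm}\Big)\frac{\cosh(\kappa_\pm t/2)}{\sinh^3(\kappa_\pm t/2)}-\frac{\Lambda r_\pm^2}6\coth(\kappa_\pm t/2).
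\]
\end{theorem}

\begin{rem}
The $\mathcal B_\pm$ are the parts of $\Tr^\flat\U$ carried by the horizons, multiplied by $-\frac12$. They are the counterparts of $\mathcal A_\pm-\frac14=-\frac14\coth(A_\pm t/4)$. For $m=0$ and $\Lambda=3$ one gets $-2\mathcal B_+=(1+e^{-3t})(1-e^{-t})^{-3}$. This is the known sum over the modes of de Sitter space, a Harish-Chandra character \cite{ADLS}.
\end{rem}

The sum in Theorem \ref{t:sds} includes the modes that come from the resonant condition. Appendix \ref{a:rc} shows that, for fixed $\Lambda$, this condition holds for only countably many $m$. That proves \cite[Conjecture 1]{OP}.

We do not obtain an asymptotic formula for $\mathcal N(R)$. Also, Theorem \ref{t:main} assumes analyticity on all of $X$, whereas the bound of \cite{J1} needs it only near the horizons.

\subsection{Outline of proof}
\begin{enumerate}
\item On the line we estimate $W$ one strip at a time and shift a contour (\S\ref{s:line}). The counterexample comes from inverse scattering (Appendix \ref{a:ex}).
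\item Averaging $\U(t)$ in time leaves only the singularities of zero energy. By (H2), these are moved to strictly lower frequencies (\S\ref{s:zero}).
\item The averaged propagator is therefore a trace class matrix on a weighted space of Fourier coefficients. Lidskii's theorem gives \eqref{e:main}, and Weyl's inequality gives the upper bound (\S\ref{s:lid}). Spaces of this kind are borrowed from hyperbolic dynamics \cite{BT,GBJ}.
\item Hadamard's parametrix gives $\mathcal B_\pm$ and the singularity of \eqref{e:twist} at $t=0$ (\S\ref{s:bh}). As in \cite{GZ}, that singularity forces the lower bound.
\end{enumerate}

\smallskip\noindent\textbf{Notation.}
Resonances are always counted with multiplicity. We put $\hat\varphi(\lambda)=\int e^{-i\lambda t}\varphi(t)\,dt$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. The constants $C,c>0$ may change from line to line. The analytic wave front set is $\WF_A$, and $\square$ ends a proof.

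\section{Outgoing solutions and the trace formula on the line}\label{s:line}

Put $\alpha_\pm=2i\lambda/A_\pm$ and $A_0=\min A_\pm$.

\begin{lemma}\label{l:W}
Assume \eqref{hyp}. For each $k\ge1$ the function $W_k=W\prod_\pm\prod_{j=1}^{k-1}(j-\alpha_\pm)$ extends holomorphically to $\Im\lambda>-(k-1)A_0/2$, where
\[
\log|W_k(\lambda)|\le Ck\log\big(M_k(k+|\lambda|)\big).
\]
Moreover $|W_k|\ge1$ for $\Im\lambda\ge C_0$. The constants $C,C_0>0$ do not depend on $k$.
\end{lemma}

\begin{proof}
We treat $f_+$ and drop the index $+$. Note that $|V_j|\le M_j$. As in \cite{OP}, set $v_0=1$ and
\[
jA^2(j-\alpha)v_j=\sum_{l=1}^jV_lv_{j-l}.
\]
Then $v_j$ is a sum of at most $2^j$ terms. Each is a product of at most $j$ coefficients $V_l$, divided by distinct factors $lA^2(l-\alpha)$ with $l\le j$. So for $j<k$, the function $v_j\prod_{l=1}^{k-1}(l-\alpha)$ is a polynomial bounded by $(CM_k(k+|\lambda|))^k$.

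We seek $f_+=e^{i\lambda x}\big(\sum_{j<k}v_je^{-jAx}+h\big)$ on $x\ge0$. The equation becomes $h''+2i\lambda h'=Vh+b$, where
\[
b=\sum_{j<k}v_je^{-jAx}\Big(V-\sum_{l<k-j}V_le^{-lAx}\Big),\qquad|b|\le kM_k\max_{j<k}|v_j|\,e^{-kAx}.
\]
We solve it through the Volterra equation
\[
h(x)=\int_x^\infty\frac{e^{2i\lambda(y-x)}-1}{2i\lambda}\,(Vh+b)(y)\,dy.
\]
For $\Im\lambda>-(k-1)A/2$ the kernel is at most $(y-x)e^{(k-1)A(y-x)}$. The equation for $e^{kAx}h$ therefore has kernel at most $(y-x)e^{-A(y-x)}$. Since $V\in L^1$, iteration gives a solution with
\[
\sup e^{kAx}(|h|+|h'|)\le C\sup e^{kAx}|b|,
\]
with $C$ independent of $k$ and $\lambda$. The solution times $\prod_{l=1}^{k-1}(l-\alpha)$ is holomorphic in $\lambda$. For $\Im\lambda>0$ we have constructed the Jost solution.

The same argument applies to $f_-$, and evaluating $W$ at $x=0$ gives the upper bound. The lower bound holds because, in the upper half-plane, $W/2i\lambda\to1$ as $|\lambda|\to\infty$ and $|j-\alpha_\pm|\ge1$.
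\end{proof}

In particular $d_V=W_k/\big(\Gamma(k-\alpha_+)\Gamma(k-\alpha_-)\big)$ is entire. It has the same zeros as $W_k$ in the half-plane of the lemma.

\begin{proof}[Proof of Theorem \ref{t:line}{\rm(a)}]
Fix $\varphi\in C_c^\infty((t_0,\infty))$ with $t_0>0$, and let $R_V(\lambda)=(P_V-\lambda^2)^{-1}$.

\Step1 For $C_0$ large,
\[
\int\varphi(t)U_V(t)\,dt=\frac1{2\pi i}\int_{\Im\lambda=C_0}\hat\varphi(\lambda)\lambda R_V(\lambda)\,d\lambda.
\]
On this line $R_V-R_0$ is trace class, with polynomially bounded trace norm. The Jost--Pais identity (see \cite[Chapter 5]{Si}) says that $W/2i\lambda$ is the perturbation determinant of the pair $P_V,P_0$. Thus $\Tr(R_V-R_0)=-(2\lambda)^{-1}\p_\lambda\log(W/\lambda)$, and
\begin{equation}\label{e:JP}
\big\langle\Tr(U_V-U_0),\varphi\big\rangle=-\frac1{4\pi i}\int_{\Im\lambda=C_0}\hat\varphi(\lambda)\Big(\frac{W'}W-\frac1\lambda\Big)d\lambda.
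\end{equation}
The term $1/\lambda$ contributes $-\frac12\hat\varphi(0)$.

\Step2 We use a standard consequence of the Jensen and Borel--Carath\'eodory inequalities \cite[\S3.9]{Ti}. Suppose $f$ is holomorphic and $\log|f/f(z_0)|\le H$ on $|z-z_0|\le4R$. Then $f$ has $O(H)$ zeros in $|z-z_0|\le R$, and the area integral of $|f'/f|$ over that disc is $O(RH)$.

Let $D\ge C_0+1$ and $\ell$ be integers. Apply this to $W_k$, with $z_0=\ell+iC_0$, $R=3D$, and $k$ a large fixed multiple of $D$. By Lemma \ref{l:W} we may take $H=Ck\log(M_k(k+|\ell|))$. The disc contains the box
\[
|\Re\lambda-\ell|\le1,\qquad-D-1\le\Im\lambda\le C_0.
\]
The area integral of $|W'/W-W_k'/W_k|$ over the box is $O(kD)$.

Let $S_D=\{-D-1\le\Im\lambda\le-D\}$. There $|\hat\varphi(\lambda)|\le C\langle\lambda\rangle^{-2}e^{-t_0D}$. Summing over $\ell$ gives
\begin{equation}\label{e:strip}
\sum_{\lambda\in S_D,\ d_V(\lambda)=0}|\hat\varphi(\lambda)|+\int_{S_D}\Big|\hat\varphi\,\frac{W'}W\Big|\le CD^3e^{-t_0D}\log M_k=e^{-t_0D+o(D)}.
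\end{equation}
The same bounds show that the sum and the integral over $-D\le\Im\lambda\le C_0$ are finite. So the series in \eqref{e:line} converges absolutely.

\Step3 Let $\chi_D(\Im\lambda)$ equal $1$ above $S_D$ and $0$ below it, with derivative bounded independently of $D$. By the Cauchy--Green formula,
\[
-\frac1{2\pi i}\int_{\Im\lambda=C_0}\hat\varphi\,\frac{W'}W\,d\lambda=\sum_\lambda\operatorname{ord}_\lambda(W)\,\chi_D(\Im\lambda)\hat\varphi(\lambda)+O\Big(\int_{S_D}\Big|\hat\varphi\,\frac{W'}W\Big|\Big).
\]
Let $D\to\infty$ and use \eqref{e:strip}. The divisor of $W$ is that of $d_V$ minus the points $-ijA_\pm/2$, $j\ge1$. In \eqref{e:JP} these points contribute $\langle\mathcal A_\pm,\varphi\rangle$.
\end{proof}

\section{Analysis of the propagator at zero energy}\label{s:zero}

We now assume (H1) and (H2). Two standard consequences of (H1) will be used.
\begin{itemize}
\item The norm of $\U(t)$ on $H^1\times L^2$ is at most $Ce^{Ct}$. Hence all resonances satisfy $\Im\lambda\le C$.
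\item Past directed causal curves move away from $\p X$. Hence for each $t_0>0$ there is a compact $Y\subset X^\circ$ such that $\U(t)f=0$ for $t\ge t_0$ whenever $f$ vanishes near $Y$.
\end{itemize}
If no circle action is given, we take the trivial one.

\subsection{The red shift}
Let $\Sigma\subset T^*X\setminus0$ be the set of null covectors that annihilate $\p_t$. Since $dt$ is timelike, null geodesics can be parametrized by $t$. This gives a homogeneous flow $\Phi_t$ on $\Sigma$. By (H1), it is defined for all $t\le0$, and for such $t$ it preserves $\Sigma\cap T^*X^\circ$.

\begin{lemma}\label{l:red}
There are $\gamma>0$ and a continuous, $\mathsf R_\vartheta$-invariant function $\g>0$ on $T^*X\setminus0$, homogeneous of degree one, such that
\[
\g(\Phi_{-t}\zeta)\ge e^{\gamma t}\g(\zeta),\qquad\zeta\in\Sigma,\quad t\ge0.
\]
\end{lemma}

\begin{proof}
Fix a norm on $T^*X$. The affine length of the past half of the geodesic through $\zeta$ is comparable to $\int_0^\infty|\Phi_{-t}\zeta|^{-1}dt$. By (H2) this is finite, so $|\Phi_{-t}\zeta|>2|\zeta|$ for some $t>0$. By compactness such a $t$ can be chosen below a fixed constant. Iterating, we find $\gamma>0$ with $|\Phi_{-t}\zeta|\ge ce^{2\gamma t}|\zeta|$.

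Choose $t_*>0$ with $ce^{\gamma t_*}\ge1$, and put $\g(\zeta)=\int_0^{t_*}e^{-\gamma s}|\Phi_{-s}\zeta|\,ds$. Then
\[
\p_t\big(e^{-\gamma t}\g(\Phi_{-t}\zeta)\big)=e^{-\gamma(t+t_*)}|\Phi_{-t-t_*}\zeta|-e^{-\gamma t}|\Phi_{-t}\zeta|\ge0.
\]
Extend $\g$ continuously off $\Sigma$ and average it over the circle.
\end{proof}

We set $\g(x,0)=0$. From now on $K$ denotes the kernel of $\mathsf R_\vartheta^*\U(t)$ on $(0,\infty)\times X^\circ\times X^\circ$.

\begin{lemma}\label{l:wf}
If $(t,x,y;0,\xi,-\eta)\in\WF_A(K)$, then $\g(x,\xi)\le e^{-\gamma t}\g(y,\eta)$.
\end{lemma}

\begin{proof}
We may assume $\xi\ne0$ and, since $\g$ is invariant, $\vartheta=0$. The second row of $K$ is $\p_t$ of the first. Let $u(t,x,y)$ be an entry of the first row, extended by zero to $t<0$. Let $P$ act in $(t,x)$. Then $Pu$ is an analytic differential operator applied to $\delta(t)\delta(x-y)$, so
\[
\WF_A(Pu)\subset\{t=0,\ x=y,\ \xi=\eta\}.
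\]
We use the following theorem \cite{H71}. If $P$ has analytic coefficients and real principal symbol $p$, then $\WF_A(u)\setminus\WF_A(Pu)$ lies in $p^{-1}(0)$. It is also invariant under the Hamilton flow of $p$ wherever the fibre derivative of $p$ is nonzero.

The first assertion gives $(x,\xi)\in\Sigma$. There the derivative of $p$ in the variable dual to $t$ is nonzero, because $dt$ is timelike. Follow the bicharacteristic backward; $(y,\eta)$ stays fixed along it. Since $u=0$ for $t<0$, it must meet $\WF_A(Pu)$. Hence $(y,\eta)=\Phi_{-t}(x,\xi)$, and Lemma \ref{l:red} applies.
\end{proof}

So $\WF(K)$ misses the conormal bundle of $\{x=y\}$, and $\iota^*K$ is defined. For $t>t_0$ it is supported in $x\in Y$. The flat trace is therefore well defined.

\subsection{Cutoff functions}
The sharp counting bound needs cutoffs that depend on a large integer $N$. Call a family $\chi_N$, supported in a fixed compact subset of $\R^d$, \emph{admissible} if
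\begin{equation}\label{e:adm}
|\hat\chi_N(\zeta)|\le C^Ne^{-c\sqrt{N|\zeta|}},\qquad\text{equivalently,}\qquad|\p^\alpha\chi_N|\le C^N(C/N)^{|\alpha|}|\alpha|!^2.
\end{equation}
We allow a family to consist of a single function with $N=1$. Then \eqref{e:adm} says that the function is Gevrey of order $2$.

Products and tensor products of admissible families are admissible. So are pullbacks by analytic diffeomorphisms. Indeed, Fa\`a di Bruno's formula bounds the derivatives of order $j$ of the pullback by $C^j\sum_{i\le j}\frac{j!}{i!}\max_{|\beta|=i}\sup|\p^\beta\chi_N|$, and $N^{j-i}i!/j!\le e^N$.

Let $\rho\ge0$ be a compactly supported Gevrey function of order $2$ with $\int\rho=1$. Let $\rho_N$ be the $N$-fold convolution of $N^d\rho(N\,\cdot)$. It is supported in the convex hull of $\supp\rho$, and
\begin{equation}\label{e:rho}
\hat\rho_N(\zeta)=\hat\rho(\zeta/N)^N.
\end{equation}
Thus $\rho_N$ is admissible. Convolving it with indicator functions gives admissible cutoffs. Taking $\psi_\nu\prod_{\mu<\nu}(1-\psi_\mu)$, for such cutoffs $\psi_\nu$, gives admissible partitions of unity.

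\begin{lemma}\label{l:cut}
Let $Q$ be compact and $F$ a closed cone with $\WF_A(u)\cap(Q\times F)=\emptyset$. If $\chi_N$ is admissible and supported in $Q$, then
\[
|\widehat{\chi_Nu}(\zeta)|\le C^Ne^{-c\sqrt{N|\zeta|}},\qquad\zeta\in F.
\]
\end{lemma}

\begin{proof}
By \cite[Lemma 8.4.4]{H1} there is a bounded sequence $u_j\in\mathcal E'$, equal to $u$ near $Q$, with $|\hat u_j(\zeta)|\le C(Cj/|\zeta|)^j$ on a conic neighbourhood of $F$. Write
\[
\widehat{\chi_Nu}(\zeta)=(2\pi)^{-d}\int\hat\chi_N(\zeta')\,\hat u_j(\zeta-\zeta')\,d\zeta'.
\]
We may assume $|\zeta|$ is large, and we take $j$ to be a small multiple of $|\zeta|$. For $|\zeta'|\le\delta|\zeta|$ with $\delta$ small,
\[
|\hat u_j(\zeta-\zeta')|\le Ce^{-c|\zeta|}\le Ce^{cN}e^{-c\sqrt{N|\zeta|}}.
\]
For $|\zeta'|>\delta|\zeta|$, use \eqref{e:adm} and the uniform polynomial bound on $\hat u_j$.
\end{proof}

\section{Applying Lidskii's theorem}\label{s:lid}

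\begin{prop}\label{p:key}
Let $\varphi_N$ be admissible and supported in $I=[t_0,t_1]\subset(0,\infty)$. Let $z_j$ be the nonzero eigenvalues of $B=\mathsf R_\vartheta^*\int\varphi_N(t)\U(t)\,dt$ on $C^\infty(X;\C^2)$, listed with algebraic multiplicity by decreasing modulus. Then
\[
|z_j|\le C^N\exp\big(-cN^{\frac12}j^{\frac1{2n}}\big),\qquad\sum_jz_j=\big\langle\Tr^\flat(\mathsf R_\vartheta^*\U),\varphi_N\big\rangle,
\]
with $C,c$ independent of $N$.
\end{prop}

\begin{proof}
\Step1 We turn $B$ into a matrix. Put $q=e^{\gamma t_0/4}>1$. Cover $Y$ by the interiors of finitely many closed cubes $Q_\nu\subset X^\circ$ in analytic charts, with sides less than $2\pi$. Let $\g_\nu(\xi)$ be the value of $\g$ at the centre of $Q_\nu$. We take the cubes so small that $q^{-1}\le\g(x,\xi)/\g_\nu(\xi)\le q$ on $Q_\nu$.

Choose admissible $\chi_\nu,\tilde\chi_\nu$ supported in $Q_\nu$, with $\sum\chi_\nu=1$ near $Y$ and $\tilde\chi_\nu=1$ near $\supp\chi_\nu$. For $k\in\Z^n$ define
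\[
(\mathsf Af)_{\nu k}=\widehat{\chi_\nu f}(k),\qquad\mathsf Sv=(2\pi)^{-n}\sum_{\nu,k}v_{\nu k}\,\tilde\chi_\nu(x)e^{ik\cdot x}.
\]
Then $\mathsf{SA}f=(\sum\chi_\nu)f$, so $B=B\mathsf{SA}$. The matrix $\mathsf B=\mathsf AB\mathsf S$ acts on the space $\mathscr S$ of rapidly decreasing $\C^2$-valued sequences. The operators $B=(B\mathsf S)\mathsf A$ and $\mathsf B=\mathsf A(B\mathsf S)$ have isomorphic generalized eigenspaces for each nonzero eigenvalue.

The entries of $\mathsf B$ are the $2\times2$ blocks
\[
b_{\nu k,\mu l}=(2\pi)^{-n}\,\mathcal F\big[\varphi_N(t)\chi_\nu(x)\tilde\chi_\mu(y)K\big](0,k,-l),
\]
where $\mathcal F$ is the Fourier transform in $(t,x,y)$. Since $K$ has finite order on compact sets,
\begin{equation}\label{e:poly}
|b_{\nu k,\mu l}|\le C^N(1+|k|+|l|)^C.
\end{equation}
By Lemma \ref{l:wf}, the points $(0,\xi,-\eta)$ of $\WF_A(K)$ over $I\times Q_\nu\times Q_\mu$ satisfy $\g_\nu(\xi)\le q^{-2}\g_\mu(\eta)$. So Lemma \ref{l:cut} gives
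\begin{equation}\label{e:good}
|b_{\nu k,\mu l}|\le C^Ne^{-c\sqrt{N(|k|+|l|)}}\qquad\text{if}\quad\g_\nu(k)\ge q^{-1}\g_\mu(l).
\end{equation}

\Step2 For $\e\ge0$ let $h_\e$ be the Hilbert space with norm
\[
\|v\|_\e^2=\sum_{\nu,k}w_{\nu k}^2\big(\langle k\rangle^2|v^{(1)}_{\nu k}|^2+|v^{(2)}_{\nu k}|^2\big),\qquad w_{\nu k}=\exp\big(\e\sqrt{N\g_\nu(k)}\big).
\]
The energy estimate shows that $\mathsf B$ is bounded on $h_0$. Fix a small $\e>0$, independent of $N$. We claim that for all indices
\begin{equation}\label{e:all}
|b_{\nu k,\mu l}|\,w_{\nu k}/w_{\mu l}\le C^Ne^{-c\sqrt{N|k|}-c\sqrt{N|l|}}.
\end{equation}
In the range of \eqref{e:good} this holds because $\e$ is small. Outside that range $w_{\nu k}/w_{\mu l}\le e^{-c\sqrt{N(|k|+|l|)}}$, and we use \eqref{e:poly}.

By \eqref{e:all}, $\mathsf B$ on $h_\e$ is the product of $\operatorname{diag}(e^{-c\sqrt{N|k|}})$, with a smaller $c$, and an operator of norm at most $C^N$. There are $O(r^n)$ indices with $|k|\le r$, so the singular values satisfy
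\[
s_j\le C^N\exp\big(-cN^{\frac12}j^{\frac1{2n}}\big).
\]
Thus $\mathsf B$ is trace class on $h_\e$. By Weyl's inequality, its $j$th eigenvalue has modulus at most $(s_1\cdots s_j)^{1/j}$, which obeys a bound of the same form. By Lidskii's theorem, the sum of its eigenvalues is $\sum_{\nu,k}\tr b_{\nu k,\nu k}$. (Both results are in \cite{Si}.)

\Step3 We identify this sum with the flat trace. Let $u=\varphi_N(t)\chi_\nu(x)\tilde\chi_\nu(y)\tr K$, and let $\psi(z)=\iint u(t,y+z,y)\,dt\,dy$. This distribution is compactly supported in $(-2\pi,2\pi)^n$. Its Fourier transform $\hat\psi(\xi)=\hat u(0,\xi,-\xi)$ decays rapidly, by Lemma \ref{l:cut}. Poisson summation gives
\[
\sum_k\tr b_{\nu k,\nu k}=(2\pi)^{-n}\sum_k\hat\psi(k)=\psi(0)=\langle\iota^*\tr K,\varphi_N\chi_\nu\rangle.
\]
Now sum over $\nu$.

\Step4 It remains to show that, for $z\ne0$, the generalized eigenspaces of $\mathsf B$ in $\mathscr S$ and in $h_\e$ agree. Clearly $h_\e\subset\mathscr S$. In this step $N$ is fixed and $C$ may depend on it.

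Let $\Pi_r$ be the projection onto the indices with $\g_\nu(k)\ge r$. By \eqref{e:good},
\[
\|\Pi_r\mathsf B(1-\Pi_{qr})\|_{h_0\to h_0}\le Ce^{-c_1\sqrt{Nr}},
\]
where $c_1>0$ is independent of $N$ and $\e$. We may assume that $\e<c_1$.

Suppose $v\in\mathscr S$ and $\|\Pi_r(\mathsf B-z)v\|_0\le Ce^{-c_1\sqrt{Nr}}$ for $r\ge1$. Then
\[
\|\Pi_rv\|_0\le C\|\Pi_{qr}v\|_0+Ce^{-c_1\sqrt{Nr}}.
\]
Iterate this $j$ times. The term $C^j\|\Pi_{q^jr}v\|_0$ tends to zero as $j\to\infty$, because $v$ decreases rapidly. Hence
\[
\|\Pi_rv\|_0\le\sum_{i\ge0}C^{i+1}e^{-c_1\sqrt{Nq^ir}}\le C'e^{-c_1\sqrt{Nr}},\qquad r\ge1.
\]
By induction along a Jordan chain, every generalized eigenvector in $\mathscr S$ obeys this bound. It therefore lies in $h_\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $z\ne0$, the generalized eigenspace of $B$ is finite dimensional. It is invariant under $L$ and the circle action, so it splits into their joint generalized eigenspaces. On the weight $k$ part of $\mathscr R_\lambda$, the operator $B-e^{ik\vartheta}\hat\varphi_N(\lambda)$ is nilpotent on each vector. Hence the $z_j$ are exactly the nonzero numbers $e^{ik_\lambda\vartheta}\hat\varphi_N(\lambda)$, with multiplicity.

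Take $\varphi_N=\rho_N$ with $\supp\rho\subset[1,2]$. By \eqref{e:rho}, there is $\delta>0$ with $|\hat\varphi_N(\lambda)|\ge2^{-N}$ for all complex $|\lambda|\le\delta N$. By Proposition \ref{p:key}, $|z_j|\ge2^{-N}$ forces $j\le CN^n$. So $\mathcal N(\delta N)\le CN^n$.

This bound and $\Im\lambda\le C$ show that the series \eqref{e:twist} converges in $\mathcal D'((0,\infty))$. By Proposition \ref{p:key} with $N=1$, the two sides of \eqref{e:twist} agree on Gevrey test functions of order $2$. These are dense.
\end{proof}

\section{Applications to black holes}\label{s:bh}

\subsection{Checking the hypotheses}\label{s:check}
Define new coordinates by
\[
dt_*=dt-\Xi(r^2+a^2)f\Delta_r^{-1}dr,\qquad d\phi_*=d\phi-\Xi af\Delta_r^{-1}dr,
\]
where $f(r)$ is analytic and $f(r_\pm)=\pm1$. The metric extends analytically across $r=r_\pm$. One can choose $f$ so that the slices $t_*=\mathrm{const}$ are spacelike \cite[Remark 1.1]{PV1}. In the coordinates $(t_*,r,\theta,\phi_*-\omega_0t_*)$ the field $T$ is $\p_{t_*}$.

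For a covector $\xi_t\,dt_*+\xi\,dr+\xi_\theta\,d\theta+\xi_\phi\,d\phi_*$, put $w=(r^2+a^2)\xi_t+a\xi_\phi$. Then
\begin{gather*}
p:=\varrho^2g^{-1}=\Delta_r\xi^2-2\Xi fw\xi-\Xi^2\frac{1-f^2}{\Delta_r}w^2+\mathcal K,\\
\mathcal K=\Delta_\theta\xi_\theta^2+\frac{\Xi^2(a\sin^2\theta\,\xi_t+\xi_\phi)^2}{\Delta_\theta\sin^2\theta}.
\end{gather*}
On $\p X$, for small $\delta$, we have $\Delta_r<0$, and $g^{-1}(dt_*,dr)$ has the sign of $-f$. This gives (H1).

Condition (H2) follows from the description of the flow in \cite{PV2}. We include a short proof. Use the Hamilton flow of $p$, whose parameter is comparable to the affine one. The quantities $\xi_t$, $\xi_\phi$ and $\mathcal K$ are conserved. Orthogonality to $T$ means $\xi_t=-\omega_0\xi_\phi$. Then $w=(r^2-r_0^2)\xi_t$, and $\mathcal K$ is a positive definite form on $T^*\mathbb S^2$.

Suppose $\mathcal K=0$. Then the covector is $\xi\,dr$ and $r=r_\pm$. Here $\dot\xi=-\Delta_r'\xi^2$ and $\dot t_*=-2\Xi f(r^2+a^2)\xi$. Since $f\Delta_r'<0$, $|\xi|$ grows exponentially as $t_*\to-\infty$. So the geodesic is past incomplete.

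Suppose $\mathcal K>0$. Then $\dot r^2=4\mathcal R(r)$ and $\ddot r=2\mathcal R'(r)$, where
\[
\mathcal R(r)=\Xi^2\xi_t^2(r^2-r_0^2)^2-\mathcal K\Delta_r.
\]
This quartic has positive leading coefficient. It is negative at $-r_0$, since $\Delta_r(-r_0)=\Delta_r(r_0)+4mr_0>0$. It is positive at $r_--\delta$ and at $r_++\delta$. It is negative at a point of $(r_-,r_+)$ equal or close to $r_0$. So $\mathcal R$ has four simple roots. Exactly two of them lie in $[r_--\delta,r_++\delta]$, and $\mathcal R<0$ between these two. No solution $r(\cdot)$ can then stay in this interval on a half-line. This proves (H2).

Theorem \ref{t:main} now gives all of Theorem \ref{t:kds} except the lower bound.

\subsection{The lower bound}
Let $E(z,z')$ be the retarded fundamental solution of $-\Box_g$. Let $\Psi$ be the isometry obtained by composing $\mathsf R_\vartheta$ with the time $t$ flow of $T$. For a function $F(z,z')$ put
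\[
\mathsf DF=(d_z-d_{z'})\big[F(\Psi z,z')\big]\big|_{z'=z}.
\]
Let $\mathbf n$ be the future unit normal to the slice $t_*=0$, and let $dS$ be its volume element. Replacing the Cauchy data $(u,Tu)$ by $(u,\mathbf nu)$ conjugates the propagator by a matrix of differential operators, and so preserves the flat trace. Green's formula then gives, as in \cite{SZ},
\begin{equation}\label{e:cur}
\Tr^\flat(\mathsf R_\vartheta^*\U(t))=\int_X\mathsf DE(\mathbf n)\,dS.
\end{equation}

We recall Hadamard's formula \cite{Fr,PPV}. For $z$ later than $z'$ in a small convex neighbourhood,
\[
2\pi E=\mathsf u\,\delta(\sigma)+\mathsf v\,\mathbf 1_{\sigma>0}.
\]
Here $\sigma$ is the squared geodesic distance, positive for timelike separation. The functions $\mathsf u,\mathsf v$ are smooth, and $\mathsf u$ is symmetric. In normal coordinates $\mathsf u=1+\frac1{12}\operatorname{Ric}(z-z',z-z')+O(|z|^3+|z'|^3)$. On the diagonal $\mathsf v=\operatorname{Scal}/24=\Lambda/6$. Wherever this formula applies,
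\begin{equation}\label{e:had}
2\pi\,\mathsf DE=\mathsf u\,\delta'(\sigma)\,\mathsf D\sigma+\delta(\sigma)(\mathsf D\mathsf u+\mathsf v\,\mathsf D\sigma)+\mathbf 1_{\sigma>0}\,\mathsf D\mathsf v.
\end{equation}

Take $\vartheta=(\omega-\omega_0)t$, so that $\Psi$ is the time $t$ flow of $Z=\p_t+\omega\p_\phi$. Put $\mathcal Z=-g(Z,Z)$, which is negative on $\p X$. As $t\to0$ we have, with smooth errors,
\[
\sigma(\Psi z,z)=t^2(\mathcal Z+O(t)),\qquad\mathsf D\sigma(\mathbf n)\,dS=4t(1+O(t))\,d\mathrm{vol},
\]
where $d\mathrm{vol}=\Xi^{-2}\varrho^2\sin\theta\,dr\,d\theta\,d\phi$. If $0$ is a regular value of $\mathcal Z$, then \eqref{e:cur} and \eqref{e:had} give
\begin{equation}\label{e:small}
\Tr^\flat(\mathsf R_\vartheta^*\U(t))=\frac2{\pi t^3}\big(J(\omega)+O(t)\big),\qquad J(\omega)=\int_X\delta'(\mathcal Z)\,d\mathrm{vol},
\end{equation}
locally uniformly in $\omega$.

\begin{lemma}\label{l:J}
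For all large $\omega$, $0$ is a regular value of $\mathcal Z$ and $J(\omega)>0$.
\end{lemma}

\begin{proof}
Put $y=\omega^2\sin^2\theta$. The slices are spacelike, so $g(\p_\phi,\p_\phi)\ge c\sin^2\theta$ and $\mathcal Z\le C-cy$. Thus only bounded $y$ matters, near the two poles. There, as $\omega\to\infty$,
\[
\mathcal Z=\frac{\Delta_r(1-a\omega\sin^2\theta)^2-\Delta_\theta\sin^2\theta\,(a-(r^2+a^2)\omega)^2}{\Xi^2\varrho^2}\longrightarrow\frac{\Delta_r}{\Xi^2(r^2+a^2)}-\frac{r^2+a^2}{\Xi}\,y
\]
in $C^\infty$, as functions of $(r,y)$. The limit has negative $y$-derivative, and it has simple zeros in $r$ at $y=0$. So $0$ is a regular value.

Now use $\sin\theta\,d\theta=dy/(2\omega^2|\cos\theta|)$ and $\delta'(\mathcal Z)=\p_y[\delta(\mathcal Z)]/\p_y\mathcal Z$, and integrate by parts in $y$. Only the boundary term at $y=0$ survives in the limit:
\[
\omega^2J(\omega)\longrightarrow\frac{2\pi}\Xi\int\delta\Big(\frac{\Delta_r}{\Xi^2(r^2+a^2)}\Big)dr=2\pi\Xi\sum_\pm\frac{r_\pm^2+a^2}{|\Delta_r'(r_\pm)|}>0.\qedhere
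\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:kds}]
Fix a large $\Omega$ and a nonzero $\varphi\in C_c^\infty((\frac12,1))$ with $\varphi\ge0$. Test \eqref{e:twist}, with $\vartheta=\Omega/R$, against $R\varphi(Rt)$. On the support, $\omega-\omega_0\in[\Omega,2\Omega]$. By \eqref{e:small} and Lemma \ref{l:J}, for large $R$ and any $M\ge1$,
\[
cR^3\le\sum_\lambda|\hat\varphi(\lambda/R)|\le C\sum_\lambda\langle\lambda/R\rangle^{-4}\le C\mathcal N(MR)+CR^3/M.
\]
The last step uses the upper bound on $\mathcal N$. Taking $M$ large gives $\mathcal N(MR)\ge cR^3$.
\end{proof}

\subsection{The horizon terms}
\begin{proof}[Proof of Theorem \ref{t:sds}]
We evaluate \eqref{e:cur} for $a=0$ and $\vartheta=0$.

\Step1 Beyond the horizons, $r$ is strictly monotone along causal curves. So $z$ and $\Psi z$ are not causally related there, and $\mathsf DE=0$.

In the static region, $E$ is the kernel of $\sin(t\sqrt{P_g})/\sqrt{P_g}$. Each of $F=E,\sigma,\mathsf u$ depends on the difference of the two times and is symmetric in the two spatial points. Hence $\mathsf DF=2\p_tF\,dt$, that is,
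\begin{equation}\label{e:sym}
\mathsf DF(\mathbf n)\,dS=2G^{-1}\p_t[F(\Psi z,z)]\;r^2dr\,d\omega.
\end{equation}
For $F=E$ this is twice the diagonal of the kernel of $U_g(t)$. After testing in $t$, it is smooth in the static region.

\Step2 Fix a horizon, drop the index $\pm$, and let $t$ range over a compact subset of $(0,\infty)$. In Kruskal coordinates, time translation is a boost that fixes the bifurcation sphere. Backward in time, it contracts the future horizon to that sphere. So for $r$ close to the horizon, an isometry moves $(\Psi z,z)$ into a small convex and causally convex neighbourhood of a point $o$ of the sphere. Thus \eqref{e:had} applies. For $F=\sigma,\mathsf u$, formula \eqref{e:sym} holds on both sides of the horizon by analyticity.

Both points lie in the totally geodesic surface through $o$ on which the angles are constant. In its normal coordinates at $o$,
\[
\sigma(z,z')=-\langle z-z',z-z'\rangle+c_0(z\wedge z')^2+O(|z|^5+|z'|^5)
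\]
for a constant $c_0$, and $\Psi$ is a linear boost of rapidity $\kappa t$. Put $s=\langle z,z\rangle$ and $S=\sinh^2(\kappa t/2)$. By boost invariance $\sigma(\Psi z,z)$ is an analytic function of $(t,s)$, so
\[
\sigma(\Psi z,z)=4sS+4c_0s^2(S+S^2)+O(s^3).
\]
Also $\sigma(\Psi z,z)=Gt^2+O(t^4)$, which gives $G=\kappa^2(s+c_0s^2)+O(s^3)$. Put $\tau(t)=4S/\kappa^2$. Using $\operatorname{Ric}=\Lambda g$, we find at $(\Psi z,z)$
\[
\sigma=G\tau+c_1G^2\tau^2+O(G^3),\qquad\mathsf u=1+c_2G\tau+O(G^2),\qquad\mathsf v=\Lambda/6+O(G),
\]
with $c_1,c_2$ independent of $t$.

\Step3 The last term of \eqref{e:had} is a bounded function, and the other terms are supported on $G=0$. So the static part of \eqref{e:cur} converges absolutely, and it equals $2\Tr^\flat U_g$.

Write $\sigma=G\tilde\tau$. Then $1/\tilde\tau=1/\tau-c_1G+O(G^2)$, so $\p_t\tilde\tau/\tilde\tau^2=\tau'/\tau^2+O(G^2)$. By \eqref{e:sym}, the singular terms are $\pi^{-1}r^2dr\,d\omega$ times
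\[
(1+c_2G\tau)\frac{\tau'}{\tau^2}\delta'(G)+\Big(c_2+\frac\Lambda6\Big)\frac{\tau'}\tau\delta(G)=\frac{\tau'}{\tau^2}\delta'(G)+\frac\Lambda6\frac{\tau'}\tau\delta(G),
\]
where we used $G\delta'(G)=-\delta(G)$. We have
\[
\frac{\tau'}\tau=\kappa\coth(\kappa t/2),\qquad\frac{\tau'}{\tau^2}=\frac{\kappa^3}4\,\frac{\cosh(\kappa t/2)}{\sinh^3(\kappa t/2)}.
\]
At a horizon, $rG'=6m/r-2$ and $r^2G''=-2$. Integrating near it gives
\[
\int\delta(G)\,r^2dr=\frac{r^2}{2\kappa},\qquad\int\delta'(G)\,r^2dr=\frac{r^2G''-2rG'}{|G'|^3}=\frac{1-6m/r}{4\kappa^3}.
\]
So the horizon $r_\pm$ contributes $-2\mathcal B_\pm$ to \eqref{e:cur}. We conclude that $\Tr^\flat\U=2\Tr^\flat U_g-2\mathcal B_+-2\mathcal B_-$, and \eqref{e:main} finishes the proof.
\end{proof}

\appendix

\section{A potential without nonzero resonances}\label{a:ex}

We use the following case of the characterization theorem of Deift--Trubowitz \cite{DT}. Let $\mathsf T$ be holomorphic in $\Im\lambda>0$ and continuous up to the real axis, with $|\mathsf T|\ge c$ and $\mathsf T=1+O(1/|\lambda|)$. Let $\mathsf r_\pm$ be Schwartz functions. Suppose that, for real $\lambda$, the matrix
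\[
S=\begin{pmatrix}\mathsf T&\mathsf r_+\\ \mathsf r_-&\mathsf T\end{pmatrix}
\]
is unitary and satisfies $S(-\lambda)=\overline{S(\lambda)}$. Then $S$ is the scattering matrix of a real potential $V$ without bound states. Moreover $V(x)=-\p_xB(x,0)$, where $B$ is the unique solution of Marchenko's equation
\begin{equation}\label{e:GLM}
B(x,y)+\Omega(x+y)+\int_0^\infty\Omega(x+y+z)B(x,z)\,dz=0,\qquad y\ge0,
\end{equation}
with $\Omega(x)=\pi^{-1}\int\mathsf r_+(\lambda)e^{2i\lambda x}d\lambda$. The reflected equation holds with $\mathsf r_-$.

\begin{proof}[Proof of Theorem \ref{t:line}{\rm(b)}]
\Step1 Take a real nonzero $\psi\in C_c^\infty((0,\beta))$. Put
\[
u(t)=\int\psi(t+s)\psi(s)\,ds,\qquad h(\lambda)=\hat\psi(\lambda)\hat\psi(-\lambda),\qquad\mathsf a(\lambda)=\exp\int_0^\infty e^{i\lambda t}u(t)\,dt.
\]
Then $\mathsf a$ is entire and has no zeros, $\mathsf a(\lambda)\mathsf a(-\lambda)=e^{h(\lambda)}$, and $h\ge0$ on $\R$.

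The function $\log((e^h-1)/h)$ is real, even and Schwartz on $\R$. Splitting its Fourier transform at $0$, we write it as $\ell(\lambda)+\ell(-\lambda)$. Here $\ell$ is bounded and holomorphic in $\Im\lambda>0$, smooth up to $\R$, and $\ell(-\lambda)=\overline{\ell(\lambda)}$ on $\R$. The function $e^{\ell}$ continues to the lower half-plane as $h^{-1}(e^h-1)e^{-\ell(-\lambda)}$. So $\mathsf b=\hat\psi e^\ell$ is entire, and $|\mathsf a|^2=1+|\mathsf b|^2$ on $\R$. Set
\[
\mathsf T=1/\mathsf a,\qquad\mathsf r_+=\mathsf b/\mathsf a,\qquad\mathsf r_-(\lambda)=-\mathsf b(-\lambda)/\mathsf a(\lambda).
\]
These satisfy the hypotheses above. Let $V$ be the resulting potential.

\Step2 The $\mathsf r_\pm$ are entire, and $|\mathsf r_\pm|\le C_j\langle\lambda\rangle^{-j}\exp(Ce^{\beta|\Im\lambda|})$ for all $j$. Moving the contour to $\Im\lambda=k/2$ gives
\[
|\Omega^{(j)}(x)|\le C_j\exp(Ce^{\beta k})\,e^{-kx}.
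\]
Equation \eqref{e:GLM} is a uniquely solvable Fredholm equation that depends smoothly on $x$, so $V$ is smooth. Once $\int_x^\infty|\Omega|\le\frac12$, we can solve \eqref{e:GLM} and its $x$-derivatives by Neumann series in $L^\infty$. This gives
\[
|V^{(j)}(x)|\le C_j\max_{i\le j+1}\ \sup_{z\ge x}|\Omega^{(i)}(z)|.
\]
The same holds at $-\infty$. So \eqref{hyp} holds with $A_\pm=1$, all $V_j^\pm=0$, and $M_k=\exp(Ce^{\beta k})$. The tails $F_\pm(s)=V(\mp\log s)$ are smooth and flat at $0$.

\Step3 The Jost solutions are entire, and $W=2i\lambda/\mathsf T=2i\lambda\,\mathsf a$ vanishes only at $0$, simply. So the resolvent has no other poles. The other zeros of $d_V$ come from the Gamma factors and cancel $\mathcal A_\pm$. Hence the right side of \eqref{e:line} is $0$.

On the other hand, \eqref{e:JP} and Fourier inversion give
\[
\Tr(U_V(t)-U_0(t))=-\tfrac12\,t\,u(t),\qquad t>0.
\]
This is not zero, since $u(0)=\|\psi\|_{L^2}^2>0$.
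\end{proof}

\section{The resonant condition for Regge--Wheeler potentials}\label{a:rc}

Let $V_\ell=Gr^{-2}(\ell(\ell+1)+rG')$, regarded as a function of $x$, where $dx=dr/G$.

\begin{prop}
For each $\Lambda>0$, there are only countably many $m$ for which some $V_\ell$ satisfies the resonant condition.
\end{prop}

\begin{proof}
We use two facts from \cite[\S1.3, Appendix A]{OP}. First, $\mathcal{RC}_j^\pm$ is the vanishing of a polynomial $\Pi_j^\pm$ in $V_1^\pm,\dots,V_j^\pm$ and $A_\pm^{-1}$, which equals $V_j^\pm$ plus terms at least quadratic in the coefficients $V_i^\pm$. Second, $\Pi_j^\pm\neq0$ for the potentials $c\operatorname{sech}^2x$ with $c\ge\frac14$.

The condition is invariant under translation and scaling. So we may assume $r_\pm=1\pm\e$ with $0<\e<1$, and $\e$ then determines $\Lambda m^2$. Put $r=1+\e z$ and $y=\e x$, with $y=0$ at $z=0$. Then
\[
\frac{dz}{dy}=\frac G{\e^2}=(1-z^2)\frac{3+\e z}{(3+\e^2)(1+\e z)}.
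\]
Hence the decay rates and coefficients of $\e^{-2}V_\ell$, as a function of $y$, are analytic in $\e\in(-1,1)$. So is each $\Pi_j^\pm$.

At $\e=0$ we have $z=\tanh y$ and $\e^{-2}V_\ell=\ell(\ell+1)\operatorname{sech}^2y$. So $\Pi_j^\pm\not\equiv0$ when $\ell\ge1$. For $\ell=0$,
\[
\e^{-2}V_0=-2\e\tanh y\operatorname{sech}^2y+O(\e^2),
\]
and $\tanh y\operatorname{sech}^2y=\pm4\sum_{j\ge1}(-1)^{j-1}j^2e^{\mp2jy}$ for $\pm y>0$. So $\p_\e\Pi_j^\pm\ne0$ at $\e=0$. Each of these countably many analytic functions therefore has a discrete set of zeros.
\end{proof}

\end{document}
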